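\documentclass[12pt,centertags,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\renewcommand{\Im}{\mathop{\mathrm{Im}}}
\renewcommand{\Re}{\mathop{\mathrm{Re}}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fR}{\mathfrak{R}}
\newcommand{\ind}{\mathbf{1}}

\title[Resonances and the shape of the support]{Scattering resonances and the shape of the support of the potential}
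\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how the resonances of $-\Delta+V$ on $\R^d$, with $d\geq 3$ odd, depend on the support of $V$. To each compact set $K$ we attach a nonlinear capacity, and we prove that it bounds the density of resonances of every bounded potential supported in $K$. For a ball, this capacity is the sharp constant of Zworski and Stefanov. It is also asymptotically attained by symmetric systems of small scatterers, whose resonances approach a new explicit distribution with no mass on the real line. For every convex support, we determine the largest density of resonances up to a factor depending only on $d$.
\end{abstract}

\maketitle

\noindent
{\bf Classification AMS 2020}: 35P25, 47A40, 31C45.

\noindent
{\bf Keywords:} Schr\"odinger operator, resonance, nonlinear capacity, singular values.

\section{Introduction}\label{S:intro}

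Throughout the paper, $d\geq 3$ is odd and $V$ is a bounded complex-valued function on $\R^d$ vanishing outside a non-empty compact set $K$. We write $V\in L^\infty(K,\C)$. The resolvent $R_V(z):=(-\Delta+V-z^2)^{-1}$, defined for $\Im z$ large, extends meromorphically to $\C$ as an operator from $L^2_{\rm comp}$ to $L^2_{\rm loc}$. Its poles, listed with multiplicity, form the set $\fR_V$ of {\it resonances}, see \cite{DZ}. Let $n_V(r)$ be the number of resonances in $\{|z|\leq r\}$ and put
$$N_V(r):=\int_0^r \frac{n_V(t)-n_V(0)}{t}\,dt .$$
We want to know how the number and the distribution of the resonances depend on $K$.

On the line, only the diameter of the support matters at leading order \cite{Z87}. In higher dimension, the precise results on the whole set $\fR_V$ concern the ball $\overline\B_a$ of radius $a$. For $K\subset\overline\B_a$, Zworski \cite{Z89b} and Stefanov \cite{St} proved that
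\begin{equation}\label{e:ZS}
dN_V(r)\leq c_da^dr^d+o(r^d),
\end{equation}
with a constant $c_d$ recalled in Section \ref{S:cap}. The potentials for which equality holds form Christiansen's class $\fM_a$ \cite{C12}. It contains the non-zero real constants on $\overline\B_a$ \cite{Z89a,St} and, by Dinh--Vu \cite{DV}, the generic potentials on this ball; see also Cunningham \cite{Cun}. Dinh and Nguy\^en \cite{DN} showed that the rescaled resonances of any element of $\fM_a$ converge to an explicit measure, the Melrose--Zworski distribution, which has positive mass on the real line.

All these results rest on separation of variables and Bessel functions. For other supports, it is known that $n_V$ generically has order $d$ \cite{C05,CH}. There are also upper bounds in terms of Lebesgue norms \cite{Cue}, and a semi-classical Weyl law in thin rectangles along $\R$ for random potentials on strictly convex domains \cite{Sj}. Here we replace the constant in \eqref{e:ZS} by the value of a variational problem which makes sense for every compact set.

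For $\lambda$ in the upper half-plane $\C_+$ and $\tau,p\geq 0$, define
$$\kappa_\lambda(\tau):=\Re\sqrt{\tau^2-\lambda^2},\qquad
F_\lambda(p):=\frac1{(2\pi)^{d-1}}\int_{\R^{d-1}}\big(p-\kappa_\lambda(|\eta|)\big)_+\,d\eta ,$$
where the square root has positive real part. The {\it energy} of a real Lipschitz function $\phi$ with compact support is
$$\cE_\lambda(\phi):=\int_{\R^d}F_\lambda(|\nabla\phi|)\,dx .$$
A non-zero function $\psi$ of this kind is {\it admissible for $K$} if $\psi\geq\frac12\diam(\supp\psi)$ on $K$. Set
$$H_K(\lambda):=2\inf_{\psi\text{ admissible}}\cE_\lambda\big((\Im\lambda)\psi\big),\qquad
c(K):=\frac d{2\pi}\int_0^\pi H_K(e^{i\theta})\,d\theta .$$
We call $c(K)$ the {\it resonance capacity} of $K$. It is increasing in $K$, invariant under isometries and homogeneous of degree $d$ under dilations. Let $s_V$ denote the scattering determinant. Our main result is the following.

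\begin{theorem}\label{T:1}
Let $K\subset\R^d$ be any compact set and let $V\in L^\infty(K,\C)$. Then, as $r\to\infty$,
$$\log|s_V(r\lambda)|\leq H_K(\lambda)r^d+o(r^d)\quad\text{for every }\lambda\in\C_+,$$
and
\begin{equation}\label{e:main}
dN_V(r)\leq c(K)r^d+o(r^d).
\end{equation}
If $K\subset\overline\B_a$, then $c(K)\leq c_da^d$, with equality if and only if $K$ contains the sphere $b\B_a$.
\end{theorem}

So \eqref{e:main} strictly improves \eqref{e:ZS} as soon as $K$ misses one point of the sphere. For a bounded open set $\Omega\supset K$, the conformal capacity ${\rm cap}_d(K,\Omega)$ is the infimum of $\int|\nabla\chi|^d$ over the functions $\chi\in C^\infty_c(\Omega)$ with $\chi\geq1$ on $K$.

\begin{corollary}\label{C:1}
The support of every potential in $\fM_a$ contains the whole sphere $b\B_a$. Moreover, there is a constant $A_d$, depending only on $d$, such that for all $K,\Omega$ as above and all $V\in L^\infty(K,\C)$,
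$$\limsup_{r\to\infty}r^{-d}n_V(r)\leq A_d\,(\diam\Omega)^d\,{\rm cap}_d(K,\Omega).$$
\end{corollary}

The next result shows that \eqref{e:main} is also asymptotically sharp for supports which are very far from a ball, and it gives the distribution of the resonances in that case. Let $\{x_1,\ldots,x_q\}$ be a non-empty set of $q$ unit vectors, invariant under $x\mapsto-x$. Let $W_1,\ldots,W_q$ be non-negative bounded functions with compact support, each bounded below by a positive constant near $0$. No symmetry is required of the $W_i$. For small $\epsilon>0$, put
\begin{equation}\label{e:Veps}
V_\epsilon(x):=\sum_{i=1}^qW_i\Big(\frac{x-x_i}\epsilon\Big),\qquad K_\epsilon:=\supp V_\epsilon,\qquad \Lambda:=\log\frac1\epsilon\cdot
\end{equation}
After a dilation, this describes $q$ fixed scatterers placed far apart; the basic case is $q=2$. Consider the measure
$$\mu_\infty:=\frac2{\pi(d-2)!}\,|\Im z|^{d-2}\,\ind_{\{\Im z<0\}}\,{\rm Leb}.$$

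\begin{theorem}\label{T:2}
Let $\varphi$ be a continuous function with compact support in $\C$ and let $\delta>0$. If $\epsilon$ is small enough, then for almost every $g\in\R$ the potential $V=gV_\epsilon$ satisfies
$$\limsup_{r\to\infty}\Big|\frac{\Lambda^{d-1}}{r^d}\sum_{z\in\fR_V}\varphi(z/r)-q\int\varphi\,d\mu_\infty\Big|\leq\delta
\quad\text{and}\quad \liminf_{r\to\infty}\frac{dN_V(r)}{r^d}\geq(1-\delta)c(K_\epsilon).$$
\end{theorem}

Unlike the Melrose--Zworski distribution, $\mu_\infty$ has no mass on $\R$ and is invariant under real translations.

Our last result treats all convex bodies, up to dimensional constants. If $a_1\geq\cdots\geq a_d>0$ are the semi-axes of the John ellipsoid of a convex body $K$, put
$$\gamma(K):=a_1^d\prod_{j=2}^{d-1}\Big(1+\log\frac{a_1}{a_j}\Big)^{-1}.$$

\begin{theorem}\label{T:3}
There is a constant $A_d>0$, depending only on $d$, such that for every convex body $K$,
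$$\limsup_{r\to\infty}r^{-d}n_V(r)\leq A_d\,\gamma(K)\quad\text{for all }V\in L^\infty(K,\C),$$
$$\liminf_{r\to\infty}r^{-d}n_{g\ind_K}(r)\geq A_d^{-1}\gamma(K)\quad\text{for almost every }g\in\R .$$
\end{theorem}

The smallest axis does not appear in $\gamma(K)$. Thus an arbitrarily thin disc carries, up to a dimensional factor, as many resonances as the ball of the same radius.

We do not prove a Weyl law for a fixed non-spherical support, and we do not claim that \eqref{e:main} is attained for every $K$. Our lower bounds hold for almost every coupling. They do not decide whether every non-zero real potential has a counting function of order $d$.

The main step of the proof is Proposition \ref{P:main}. It bounds products of singular values of the free resolvent by following the Gram determinant of a space of Helmholtz solutions across the level sets of $\psi$. Differentiating a Gram determinant along spheres is an idea used by Colding--Minicozzi \cite{CM} and Li--Wang \cite{LW} to count harmonic functions. The form of $F_\lambda$ was suggested by the role of Ronkin functions in non-Hermitian band theory \cite{WSW}. For the lower bounds, we use self-adjointness on the imaginary axis, as in Lax--Phillips \cite{LP} and Vasy \cite{Va}, and subharmonicity in the coupling constant, as in Christiansen \cite{C05} and Dinh--Vu \cite{DV}.

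\medskip
\noindent
{\it Notation and convention.}
We always write $y:=\Im\lambda$. The unit sphere of $\R^d$ is $\Sb^{d-1}$, its area is $|\Sb^{d-1}|$, and $\D(R)$ is the disc $\{|z|<R\}$. The boundary of $\Omega$ is $b\Omega$. We put $t_+:=\max(t,0)$ and $\log^+:=(\log)_+$. The singular values of a compact operator are $\sigma_1\geq\sigma_2\geq\cdots$; see \cite{GK} for the inequalities of Weyl and Horn. The constants $C,c>0$, and those implied by $\lesssim$ and $O(\cdot)$, do not depend on $r$.

\section{Properties of the resonance capacity}\label{S:cap}

We will use the identity
\begin{equation}\label{e:spheres}
(2\pi)^{1-d}\,|\Sb^{d-1}|\,|\Sb^{d-2}|=\frac2{(d-2)!}\cdot
\end{equation}

\begin{lemma}\label{L:F}
The function $\kappa_\lambda$ is strictly increasing and $\kappa_\lambda(0)=y$. The function $F_\lambda$ is convex, non-decreasing and of class $C^1$. It vanishes on $[0,y]$ and satisfies
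$$F_\lambda'(p)=(2\pi)^{1-d}\vol\{\eta:\ \kappa_\lambda(|\eta|)<p\},\qquad |\Sb^{d-1}|\,F_\lambda(p)\leq\frac2{d!}\,(p+|\lambda|)^d .$$
\end{lemma}
\begin{proof}
We have $\kappa_\lambda'(\tau)=\tau\Re\big(1/\sqrt{\tau^2-\lambda^2}\big)>0$ for $\tau>0$. Since $\Re\sqrt w\geq\sqrt{(\Re w)_+}$, we also have $\kappa_\lambda(\tau)\geq\tau-|\lambda|$. The lemma follows from the definition of $F_\lambda$ and \eqref{e:spheres}.
\end{proof}

As an infimum of continuous functions, $H_K$ is upper semi-continuous on $\C_+$. It is homogeneous of degree $d$ because $F_{t\lambda}(tp)=t^dF_\lambda(p)$.

Recall from \cite{St,DN} the functions
$$\rho(z):=\log\frac{1+\sqrt{1-z^2}}z-\sqrt{1-z^2},\qquad
h_d(\theta):=\frac4{(d-2)!}\int_0^\infty\frac{(-\Re\rho(te^{i\theta}))_+}{t^{d+1}}\,dt,$$
defined for $z\in\C_+$ and $0<\theta<\pi$, and the constant $c_d:=\frac d{2\pi}\int_0^\pi h_d(\theta)d\theta$.

\begin{lemma}\label{L:ball}
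If $K\subset\overline\B_a$, then $H_K(e^{i\theta})\leq a^dh_d(\theta)$ for $0<\theta<\pi$. The inequality is strict if $K$ does not contain $b\B_a$.
\end{lemma}
\begin{proof}
Let $\lambda=e^{i\theta}$ and $p_\ell(t):=\kappa_\lambda(\ell/t)$ for $\ell,t>0$. Since $\rho'(z)=-\sqrt{1-z^2}/z$, the function $t\mapsto-\ell\Re\rho(\lambda t/\ell)$ is a primitive of $p_\ell$. It equals $yt+O(1/t)$ at infinity. Hence
$$G(\ell):=-\ell\Re\rho(\lambda a/\ell)=ya-\int_a^\infty(p_\ell(t)-y)\,dt .$$
So $G$ decreases from $ya$ to $-\infty$. Let $L$ be its zero. Define a vector field $X$ by $X:=0$ on $\B_a$ and $X(x):=-p_L(|x|)\,x/|x|$ outside $\B_a$. By \eqref{e:spheres},
$$|\Sb^{d-1}|\,t^{d-1}F_\lambda(p_L(t))=\frac2{(d-2)!}\int_0^L\big(p_L(t)-p_\ell(t)\big)\ell^{d-2}d\ell .$$
We integrate over $t>a$ and then use the new variable $a/\ell$. This gives
\begin{equation}\label{e:radial}
\int_{\R^d}F_\lambda(|X|)=\frac2{(d-2)!}\int_0^LG(\ell)\,\ell^{d-2}d\ell=\frac12a^dh_d(\theta).
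\end{equation}

Fix $\chi,\beta\in C_c^\infty(\R^d,\R)$ with $\chi=1$ on $\overline\B_a$ and $\beta=0$ on $K$. For $R$ large and $\tau\geq0$, put $\eta_R:=\int_R^\infty(p_L-y)\,dt$ and
$$\phi(x):=\Big(\int_{\max(|x|,a)}^Rp_L(t)\,dt\Big)_++\eta_R\chi(x)-\tau\beta(x).$$
This function is supported in $\overline\B_R$. It equals $yR$ on $K$ because $G(L)=0$. So $\phi/y$ is admissible. Letting $R\to\infty$, we get
$$H_K(\lambda)\leq2I(\tau),\qquad\text{where}\quad I(\tau):=\int F_\lambda(|X-\tau\nabla\beta|).$$
The first assertion follows from \eqref{e:radial} by taking $\tau=0$.

If $K$ misses a point of $b\B_a$, choose $\beta\geq0$ positive at this point. For $\tau$ small, the ball $\B_a$ does not contribute to $I(\tau)$, since $F_\lambda=0$ on $[0,y]$. By Lemma \ref{L:F}, $F_\lambda'(p_L(t))=ct^{1-d}$ for some $c>0$. Therefore,
$$I'(0)=c\int_{\Sb^{d-1}}\int_a^\infty\partial_t\big(\beta(t\omega)\big)\,dt\,d\omega=-c\int_{\Sb^{d-1}}\beta(a\omega)\,d\omega<0,$$
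and the inequality is strict.
\end{proof}

We now consider the sets $K_\epsilon$ of \eqref{e:Veps}. Fix $A\geq1$ such that each $W_i$ is supported in $\B_A$ and is at least $1/A$ on $\B_{1/A}$. Put
$$H_\infty(\lambda):=\frac4{d!}\,y_+^d .$$
Its Riesz measure $\frac1{2\pi}\Delta H_\infty$ is the image of $\mu_\infty$ under $z\mapsto-z$.

\begin{lemma}\label{L:dilute}
For $\lambda\in\C_+$ and $\tau\geq0$, there is a Lipschitz function $\phi$, supported in $\overline\B_2$, such that $\phi\geq y(1-A\epsilon)+\tau$ on $K_\epsilon$ and
$$2\Lambda^{d-1}\cE_\lambda(\phi)\leq\frac{4q}{d!}\,\tau^d+o(1)\quad\text{as }\epsilon\to0,$$
uniformly for bounded $\lambda$ and $\tau$. In particular, $\Lambda^{d-1}H_{K_\epsilon}\leq qH_\infty+o(1)$ uniformly on bounded subsets of $\C_+$.
\end{lemma}
\begin{proof}
Let $\beta$ be the continuous function equal to $1$ for $|x|\leq A\epsilon$, equal to $0$ for $|x|\geq\Lambda^{-2}$, and affine in $\log|x|$ in between. Then $\int|\nabla\beta|^d=(1+o(1))|\Sb^{d-1}|\Lambda^{1-d}$. Take
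$$\phi(x):=y(2-|x|)_++\tau\sum_i\beta(x-x_i).$$
Outside the $q$ disjoint balls $\{|x-x_i|<\Lambda^{-2}\}$ we have $|\nabla\phi|\leq y$, so the energy density vanishes. On the $i$-th ball, Lemma \ref{L:F} gives
$$|\Sb^{d-1}|\,F_\lambda(|\nabla\phi|)\leq\frac2{d!}\big(2|\lambda|+\tau|\nabla\beta(x-x_i)|\big)^d .$$
The ball has volume $O(\Lambda^{-2d})$, so the estimate follows from Minkowski's inequality. For $\tau=y(1+A\epsilon)$, the function $\phi/y$ is admissible for $K_\epsilon$. This gives the last assertion.
\end{proof}

\section{Singular values of the free resolvent}\label{S:sing}

The family $\ind_KR_0(z)\ind_K$ is entire, and its norm on $L^2(K)$ is $O(1/|z|)$ for $\Im z\geq0$. The operator $Q(z):=R_0(-z)-R_0(z)$ has the kernel
\begin{equation}\label{e:Q}
Q(z;x,x')=-\frac i2\,\frac{z^{d-2}}{(2\pi)^{d-1}}\int_{\Sb^{d-1}}e^{iz\omega\cdot(x-x')}d\omega,
\end{equation}
see \cite[Section 3.1]{DZ}. Put $Q_K(z):=\ind_KQ(z)\ind_K$ and
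$$S_K(z):=\sum_j\log^+\sigma_j(Q_K(z)).$$
We begin with a rough estimate.

\begin{lemma}\label{L:box}
Assume that $K\subset\prod_k[-Ba_k,Ba_k]$ with $1=a_1\geq\cdots\geq a_d>0$, and put $L_k:=1+\log(1/a_k)$. There is $C=C(d,B)$ such that for $r\geq1$, $|z|\leq r$ and $T\geq0$, we have $\|Q_K(z)\|\leq e^{Cr}$ and
$$\sigma_j(Q_K(z))\leq e^{Cr-T}\quad\text{when}\quad j>2\prod_{k=1}^{d-1}(1+T/L_k).$$
\end{lemma}
\begin{proof}
The first bound is clear. In \eqref{e:Q}, expand $e^{iz\omega\cdot x}=\sum_\alpha(izx)^\alpha\omega^\alpha/\alpha!$. On $K$ we have $|x^\alpha|\leq(eB)^{|\alpha|}e^{-\sum\alpha_kL_k}$. So the terms with $\sum\alpha_kL_k>T$ give an operator of norm at most $e^{Cr-T}$. The other terms give an operator whose rank is at most the dimension of the span on $\Sb^{d-1}$ of the $\omega^\alpha$ with $\sum\alpha_kL_k\leq T$. Since $\omega_d^2=1-\sum_{k<d}\omega_k^2$ and $L_k\leq L_d$, those with $\alpha_d\leq1$ already generate this span.
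\end{proof}

Taking all the $a_k$ equal to $1$, we obtain for any $K$, and for $|z|\leq r$ with $r$ large,
\begin{equation}\label{e:rough}
\sum_{j>Cr^{d-1}}\sigma_j(Q_K(z))\leq e^{-r}\qquad\text{and}\qquad S_K(z)\leq Cr^d .
\end{equation}

The next lemma is a standard estimate for the Dirichlet-to-Neumann map. We include a proof in order to make the dependence on the domain clear.

\begin{lemma}\label{L:DN}
Fix $\lambda\in\C_+$. Let $\Omega$ be a bounded open set with smooth boundary $\Sigma$ and outer normal $\mathbf n$. Put $B_r:=r\kappa_\lambda(\sqrt{-\Delta_\Sigma}/r)$ for $r\geq1$. If $u\in C^\infty(\overline\Omega)$ satisfies $(\Delta+r^2\lambda^2)u=0$ and $f:=u|_\Sigma$, then
$$\|u\|_{L^2(\Omega)}\leq C\|f\|_{L^2(\Sigma)}\qquad\text{and}\qquad
\Re\int_\Sigma\overline u\,\partial_{\mathbf n}u\geq\Big(1-\frac Cr\Big)\langle B_rf,f\rangle .$$
The constant $C$ is uniform when $\Omega$ varies in a compact smooth family.
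\end{lemma}
\begin{proof}
For $h\in L^2(\Omega)$, let $w_h$ solve $(\Delta+r^2\lambda^2)w_h=h$ with $w_h=0$ on $\Sigma$. As $\lambda^2\notin[0,\infty)$, we have $\|w_h\|\lesssim r^{-2}\|h\|$. Hence $\|w_h\|_{H^2}\lesssim\|h\|$ and $\|w_h\|_{H^1}\lesssim r^{-1}\|h\|$. The trace inequality gives
\begin{equation}\label{e:trace}
\|\partial_{\mathbf n}w_h\|_{L^2(\Sigma)}\lesssim r^{-1/2}\|h\|.
\end{equation}
The first estimate follows, because $\int_\Omega uh=\int_\Sigma f\,\partial_{\mathbf n}w_h$.

Let $t$ be the distance to $\Sigma$. In a collar of $\Sigma$ we can write $\Delta=\partial_t^2+\alpha\partial_t+\Delta_t$, where $\alpha$ is smooth and $\Delta_t$ is a smooth family of second order operators on $\Sigma$ with $\Delta_0=\Delta_\Sigma$. The normal operator $M:=\sqrt{-\Delta_\Sigma-r^2\lambda^2}$ has real part $B_r$. As functions of $\Delta_\Sigma$, both $|M|$ and $B_r$ are comparable to $(r^2-\Delta_\Sigma)^{1/2}$.

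Put $v:=\chi(t)e^{-tM}f$, where $\chi$ is a cut-off supported in the collar and equal to $1$ near $0$. Put also $h:=(\Delta+r^2\lambda^2)v$. By the spectral theorem,
$$\|h\|^2\lesssim\int_0^\infty\Big(\|B_re^{-tB_r}f\|^2+t^2\|B_r^2e^{-tB_r}f\|^2\Big)dt\lesssim\langle B_rf,f\rangle .$$
We have $u=v-w_h$, so $\partial_{\mathbf n}u=Mf-\partial_{\mathbf n}w_h$. The second estimate follows from \eqref{e:trace} and $\|f\|^2\lesssim r^{-1}\langle B_rf,f\rangle$.
\end{proof}

\begin{proposition}\label{P:main}
Fix $\lambda\in\C_+$ and $C_0>0$. Let $\phi$ be a real Lipschitz function whose support has diameter at most $D$, and assume that $\phi\geq m>0$ on $K$. Then, as $r\to\infty$, uniformly for $0\leq N\leq C_0r^{d-1}$,
$$\sum_{j\leq N}\log\sigma_j(Q_K(r\lambda))\leq Nr(yD-2m)+2\cE_\lambda(\phi)r^d+o(r^d).$$
In particular, $\limsup_{r\to\infty}r^{-d}S_K(r\lambda)\leq H_K(\lambda)$.
\end{proposition}
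\begin{proof}
Since $Nr\leq C_0r^d$, we may change $m$ and $D$ by arbitrarily small amounts. By convexity, mollifying does not increase the energy. So we can assume that $\phi$ is smooth.

For a regular value $s\in(0,m)$, the open set $\Omega_s:=\{\phi>s\}$ is bounded, contains $K$ and has the smooth boundary $\Sigma_s:=\{\phi=s\}$. Fix $0<\delta<m$. By Sard's theorem, there are finitely many disjoint compact intervals of regular values in $(0,m)$ whose union $J$ has length at least $m-\delta$. Let $s_0:=\min J$. Let $P:L^2(\Sigma_{s_0})\to L^2(K)$ be the operator which solves the Dirichlet problem for $\Delta+r^2\lambda^2$ in $\Omega_{s_0}$ and restricts the solution to $K$. We claim that
\begin{equation}\label{e:P}
2\sum_{j\leq N}\log\sigma_j(P)\leq-2Nr(m-\delta)+2\cE_\lambda(\phi)r^d+o(r^d).
\end{equation}

Consider an $N$-dimensional space $Z$ of solutions, smooth on $\overline\Omega_{s_0}$, on which the restriction to $L^2(K)$ is injective. For $s\in J$, define a Hermitian form on $Z$ by
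$$\mathfrak q_s(u):=\int_{\Sigma_s}|u|^2|\nabla\phi|=-\int_{\Omega_s}{\rm div}\big(|u|^2\nabla\phi\big).$$
It is positive definite by the first estimate of Lemma \ref{L:DN}. Let $\Gamma(s)$ be the logarithm of its determinant in a fixed basis of $Z$. By the coarea formula and Lemma \ref{L:DN},
\begin{equation}\label{e:dq}
\frac d{ds}\mathfrak q_s(u)=-2\Re\int_{\Sigma_s}\overline u\,\partial_{\mathbf n}u+\int_{\Sigma_s}|u|^2\frac{\Delta\phi}{|\nabla\phi|}
\leq-2\Big(1-\frac Cr\Big)\langle B_ru,u\rangle+C\mathfrak q_s(u).
\end{equation}
Let $e_1(s)\leq e_2(s)\leq\cdots$ be the eigenvalues of the form $r^{-1}\langle B_rf,f\rangle$ on $L^2(\Sigma_s)$ relative to the form $\int_{\Sigma_s}|f|^2|\nabla\phi|$. By Weyl's bound for $\Delta_{\Sigma_s}$, at most $Cr^{d-1}$ of them are below $2$, uniformly in $s\in J$. We sum \eqref{e:dq} over a $\mathfrak q_s$-orthonormal basis of $Z$. For $r$ large, the min-max principle gives
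\begin{equation}\label{e:dG}
\Gamma'(s)\leq-2(r-C)\sum_{k\leq N}e_k(s)+CN\leq-2Nr+2r\sum_k(1-e_k(s))_++Cr^{d-1}.
\end{equation}

The number of $e_k(s)$ below $t$ is the number of negative eigenvalues of $r^{-1}B_r-t|\nabla\phi|$. This is a self-adjoint pseudodifferential operator on $\Sigma_s$ with semi-classical parameter $1/r$ and principal symbol $\kappa_\lambda(|\eta|)-t|\nabla\phi(x)|$. The zero set of this symbol has measure zero. By the semi-classical Weyl law \cite{DS}, the number in question is
$$\Big(\frac r{2\pi}\Big)^{d-1}\vol\big\{(x,\eta)\in T^*\Sigma_s:\ \kappa_\lambda(|\eta|)<t|\nabla\phi(x)|\big\}+o(r^{d-1}).$$
We integrate over $0<t<1$ and $s\in J$. Dominated convergence and the coarea formula give
\begin{equation}\label{e:Weyl}
\lim_{r\to\infty}r^{1-d}\int_J\sum_k(1-e_k(s))_+\,ds=\int_J\int_{\Sigma_s}\frac{F_\lambda(|\nabla\phi|)}{|\nabla\phi|}\,ds\leq\cE_\lambda(\phi).
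\end{equation}
The left-hand side does not depend on $Z$ or $N$.

It remains to cross the gaps of $J$. If $s<s'$ are the end points of a gap, then $\Sigma_{s'}$ is a compact subset of $\Omega_s$. Lemma \ref{L:DN} and interior elliptic estimates give $\mathfrak q_{s'}\leq Cr^2\mathfrak q_s$. In the same way, $\|u\|^2_{L^2(K)}\leq C\mathfrak q_{\max J}(u)$. These finitely many steps increase the logarithm of the determinant by at most $O(N\log r)=o(r^d)$. Together with \eqref{e:dG} and \eqref{e:Weyl}, this bounds the logarithm of the ratio of the Gram determinants of $Z$ in $L^2(K)$ and in $L^2(\Sigma_{s_0})$ by the right-hand side of \eqref{e:P}. The supremum of this ratio over $Z$ is $\prod_{j\leq N}\sigma_j(P)^2$. The claim follows.

The kernel \eqref{e:Q} solves the Helmholtz equation in each variable. Hence $Q_K(r\lambda)=PQ_\Sigma P^t$, where $Q_\Sigma$ is the operator on $L^2(\Sigma_{s_0})$ with the same kernel and $P^t$ is the transpose of $P$. As $\Sigma_{s_0}$ has diameter at most $D$, we have $\|Q_\Sigma\|\lesssim r^{d-2}e^{ryD}$. Horn's inequality and \eqref{e:P} give the first assertion, since $\delta$ is arbitrary.

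For the second one, take $\phi=y\psi$ with $\psi$ admissible, $D=\diam(\supp\psi)$ and $m=yD/2$. Let $N$ be the number of singular values larger than $1$. It is $O(r^{d-1})$ by \eqref{e:rough}.
\end{proof}

We turn to lower bounds. For a bounded $V\geq0$ supported in $K$, let $\zeta_j(z)$ be the eigenvalues of
$$T_V(z):=V^{1/2}R_0(-z)V^{1/2},$$
repeated with algebraic multiplicity and ordered by decreasing modulus. For $t>0$, put $E_tf(\omega):=\int e^{t\omega\cdot x}f(x)\,dx$, viewed as an element of $L^2(\Sb^{d-1})$.

\begin{lemma}\label{L:axis}
Let $V\geq0$ be bounded below by a positive constant on a set $K'=-K'$, and let $t$ be large enough. If $\|E_tf\|\geq\Theta\|f\|$ on an $n$-dimensional subspace of $L^2(K')$, with $\Theta\geq1$, then $|\zeta_n(it)|\geq\Theta^2$.
\end{lemma}
\begin{proof}
The kernel of $T_V(it)$ is real and symmetric. Hence, for $t$ large,
$$|\zeta_n(it)|=\sigma_n(T_V(it))\geq c\,\sigma_n\big(\ind_{K'}R_0(-it)\ind_{K'}\big)\geq c\big(\sigma_n(Q_{K'}(it))-1\big).$$
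By \eqref{e:Q}, $Q_{K'}(it)$ is a non-zero constant times $t^{d-2}E_t^*E_t$, composed with the unitary operator $f(x)\mapsto f(-x)$ of $L^2(K')$. So $\sigma_n(Q_{K'}(it))\geq ct^{d-2}\Theta^2$, and the lemma follows because $d\geq3$.
\end{proof}

We will use the following classical form of the Bernstein--Walsh inequality. On polynomials of degree at most $l$, the $L^2$ norms on $\Sb^{d-1}$ and on a fixed spherical cap are comparable up to a factor $C^{l+1}$. For polynomials on $\R^{d-1}$, the same is true of the $L^2$ norm on a fixed cube and the largest modulus of a coefficient. Let $\cP_l$ be the span of the spherical harmonics of degree at most $l$. Then $\dim\cP_l\sim2l^{d-1}/(d-1)!$ as $l\to\infty$.

\begin{lemma}\label{L:low1}
Let $V=V_\epsilon$ and $\delta>0$. If $\epsilon$ is small enough, then for $t$ large and $0\leq l\leq t/(2\Lambda)$,
$$\log|\zeta_j(it)|\geq2(1-\delta)t-2l\Lambda\qquad\text{for}\quad j\leq q\dim\cP_l .$$
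\end{lemma}
\begin{proof}
Let $Y$ be a spherical harmonic of degree $k\leq l$. The Funk--Hecke formula gives $\int e^{\tau\omega\cdot\omega'}Y(\omega')d\omega'=b_k(\tau)Y(\omega)$. Here $b_k$ is a power series with non-negative coefficients and first term $|\Sb^{d-1}|\tau^k/\big(d(d+2)\cdots(d+2k-2)\big)$. As $d+2k\leq t$, we get $b_k(ts)\geq s^k$ for $s>0$. So $E_t$ sends $Y(x/|x|)\ind_{\{|x|<\epsilon/A\}}$ to a multiple of $Y$, with a factor at least $(\epsilon/A)^{k+d}/(k+d)$.

Let $K'$ be the union of the balls $\{|x-x_i|<\epsilon/A\}$. By translation, we obtain a subspace of $L^2(K')$ of dimension $q\dim\cP_l$ on which
$$E_tf=\sum_ie^{t\omega\cdot x_i}p_i,\qquad p_i\in\cP_l,\qquad \max_i\|p_i\|\geq c_\epsilon t^{-1}(\epsilon/A)^l\|f\|.$$
We can assume that $\delta<1/2$, and that for $k\neq i$ we have $\omega\cdot x_k\leq1-\delta$ on the cap $\{\omega\cdot x_i\geq1-\delta/2\}$. Choose $i$ with $\|p_i\|$ maximal and restrict to this cap. We get
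$$\|E_tf\|\geq\big(e^{t(1-\delta/2)}C_\delta^{-l-1}-qe^{t(1-\delta)}\big)\|p_i\| .$$
The ratio $l/t\leq1/(2\Lambda)$ is small when $\epsilon$ is small. So $\|E_tf\|\geq e^{t(1-\delta)}\epsilon^l\|f\|$ for $t$ large, and Lemma \ref{L:axis} applies.
\end{proof}

\begin{lemma}\label{L:low2}
With $a_k,L_k$ as in Lemma \ref{L:box}, assume that $K$ contains $K':=\prod_k[-a_k/d,a_k/d]$, and let $V=\ind_K$. There is $c=c(d)>0$ such that, for $t$ large, at least $ct^{d-1}/(L_1\cdots L_{d-1})$ of the $|\zeta_j(it)|$ exceed $e^{ct}$.
\end{lemma}
\begin{proof}
Let $0<\delta\leq1/(3d)$. Put $n_k:=\lfloor\delta t/L_k\rfloor$ for $k<d$ and $n_d:=0$. Let $\chi_k$ be the convolution of $n_k+1$ copies of the uniform probability density on a centered interval of length $a_k/(d(n_k+1))$. For $\nu\leq n_k$, its $\nu$-th derivative is bounded by $(2d(n_k+1)/a_k)^{\nu+1}$.

Let $\chi$ be the translate of $\chi_1\otimes\cdots\otimes\chi_d$ by $(1/(2d),0,\ldots,0)$. It is supported in $K'$, and $E_t\chi(\omega)\geq e^{t\omega_1/(2d)}$ by Jensen's inequality. Let $p$ be a polynomial in $\omega_1,\ldots,\omega_{d-1}$, of degree at most $n_k$ in $\omega_k$, and let $|p|$ be the largest modulus of its coefficients. The function $f:=p(-\partial/t)\chi$ satisfies $E_tf=pE_t\chi$. For $t$ large,
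$$\|f\|\leq t^C|p|\prod_{k<d}a_k^{-n_k}\leq e^{d\delta t}|p| .$$
The projection of the cap $\{\omega_1\geq1/2\}$ on the first $d-1$ coordinates contains a cube. Hence $\|E_tf\|\geq e^{t/(4d)-C\delta t}|p|$ for $t$ large, with $C=C(d)$. It remains to choose $\delta$ small in terms of $d$ and to apply Lemma \ref{L:axis}.
\end{proof}

\section{Number and distribution of the resonances}\label{S:res}

We need three known facts, see \cite[Chapter 3]{DZ} and \cite{C12,DV,DN}. First, apart from finitely many points, the resonances are the opposites of the zeros of $s_V$ in $\C_+$, with the same multiplicities. Second, as $r\to\infty$,
\begin{equation}\label{e:Jensen}
N_V(r)=\frac1{2\pi}\int_0^\pi\log|s_V(re^{i\theta})|\,d\theta+O(r^{d-1}).
\end{equation}
Third, if $\Im z\geq0$ and $\|VR_0(z)\ind_K\|\leq1/2$, then
\begin{equation}\label{e:det}
s_V(z)=\det\Big(I+\big(I+VR_0(z)\ind_K\big)^{-1}VQ_K(z)\Big).
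\end{equation}
The hypothesis holds when $\|V\|_\infty\leq c|z|$, with $c$ depending only on $K$. For such $V$ and for $|z|=r$ large, Weyl's inequality and \eqref{e:rough} give
\begin{equation}\label{e:upper}
\log|s_V(z)|\leq\sum_j\log\big(1+2cr\,\sigma_j(Q_K(z))\big)\leq S_K(z)+O(r^{d-1}\log r)\leq Cr^d .
\end{equation}

For $V\geq0$, put
$$M_V(z):=\sum_j\log^+|\zeta_j(z)|=\max_{N\geq0}\sum_{j\leq N}\log|\zeta_j(z)| .$$
The $N$-th sum on the right is the logarithm of the spectral radius of the $N$-th exterior power of $T_V(z)$. By Vesentini's theorem \cite[Section 6.4]{Ra}, it is subharmonic on $\C$. Locally, only finitely many $N$ compete for the maximum, so $M_V$ is subharmonic too. It vanishes for $\Im z\leq0$ and $|z|$ large.

Let $r_n:=e^{\sqrt n}$, so that $r_{n+1}/r_n\to1$.

\begin{proposition}\label{P:coupling}
Let $V\geq0$ be bounded with compact support. Let $\varpi$ be a finite positive measure with compact support in $\overline\C_+\setminus\{0\}$. Then for almost every $g\in\R$,
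$$\int\log|s_{gV}(r_n\lambda)|\,d\varpi(\lambda)\geq\int M_V(r_n\lambda)\,d\varpi(\lambda)-o(r_n^d)\quad\text{as }n\to\infty .$$
\end{proposition}
\begin{proof}
Write $r=r_n$ and $R:=cr$ with $c$ small. For $\lambda\in\supp\varpi$, the function $g\mapsto s_{gV}(r\lambda)$ is holomorphic on $\D(R)$ and equals $1$ at $0$. By \eqref{e:det}, it is the determinant of
$$\big(I+gVR_0(r\lambda)\ind_K\big)^{-1}\big(I+gVR_0(-r\lambda)\ind_K\big).$$
So its zeros, with multiplicity, are the points $-1/\zeta_j(r\lambda)$ which lie in $\D(R)$. By \eqref{e:upper}, there is a constant $C_1>0$ such that
$$\Phi(g):=C_1-r^{-d}\int\log|s_{gV}(r\lambda)|\,d\varpi(\lambda)$$
is non-negative and superharmonic on $\D(R)$. By Jensen's formula, its mean on the unit circle is
$$\overline\Phi=C_1-r^{-d}\int M_V(r\lambda)\,d\varpi(\lambda)\leq C_1 .$$

Write $\Phi=h+\int G(\cdot,w)\,d\nu(w)$, where $h\geq0$ is harmonic, $\nu$ is a positive measure and $G$ is the Green function of $\D(R)$. The mean of $G(\cdot,w)$ on the unit circle is $k(w):=\log(R/\max(1,|w|))$. Thus $\overline\Phi=h(0)+\int k\,d\nu$.

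Fix $B,\delta>0$ and consider $|g|\leq B$. By Harnack's inequality, there is $B'>1$ such that, for $R$ large, $h(g)\leq(1+\delta)h(0)$ and $G(g,w)\leq(1+\delta)k(w)$ for $|w|\geq B'$. For $|w|<B'$ we have
$$G(g,w)\leq k(w)+\log(2B')+\log^+|g-w|^{-1}.$$
Moreover, $m:=\nu(\D(B'))\leq2C_1/\log R$ for $R$ large. It follows that
$$\Phi(g)\leq\overline\Phi+\delta C_1+o(1)+\Psi(g),\qquad\text{where}\quad\Psi(g):=\int_{\D(B')}\log^+|g-w|^{-1}d\nu(w).$$

If $m>0$, the convexity of the exponential shows that $\int_{-B}^Be^{\Psi(g)/(2m)}dg$ is bounded in terms of $B$ only. So in all cases, the set $\{\Psi>\delta\}\cap[-B,B]$ has length $O(R^{-\delta/(4C_1)})$. These lengths are summable along the sequence $r_n$. By the Borel--Cantelli lemma, $\limsup_n(\Phi(g)-\overline\Phi)\leq\delta(C_1+1)$ for almost every $g\in[-B,B]$. Since $B$ and $\delta$ are arbitrary, the proposition follows.
\end{proof}

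\medskip
\noindent{\bf End of the proof of Theorem \ref{T:1}.}
The pointwise bound follows from \eqref{e:upper} and Proposition \ref{P:main}. By \eqref{e:upper}, the functions $r^{-d}\log|s_V(re^{i\theta})|$ are uniformly bounded above. So Fatou's lemma and \eqref{e:Jensen} give \eqref{e:main}.

Let $K\subset\overline\B_a$. By Lemma \ref{L:ball}, $c(K)\leq c_da^d$, and the inequality is strict if $K$ does not contain $b\B_a$. Since $\fM_a$ is not empty, \eqref{e:main} forces $c(\overline\B_a)=c_da^d$.

Assume finally that $K\supset b\B_a$. Let $\psi$ be admissible for $K$ and put $m:=\frac12\diam(\supp\psi)$. Consider the function equal to $m$ on $\overline\B_a$ and to $\min(\psi,m)$ elsewhere. It is Lipschitz and its gradient is not larger than that of $\psi$. Its support lies in the convex hull of $\supp\psi$, so it is admissible for $\overline\B_a$. Hence $c(K)\geq c(\overline\B_a)$.
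\hfill$\square$

\medskip
\noindent{\bf End of the proof of Corollary \ref{C:1}.}
The first assertion is Theorem \ref{T:1} applied to $K=\supp V$. For the second one, let $\chi\in C_c^\infty(\Omega)$ with $\chi\geq1$ on $K$. Then $\psi:=\frac12(\diam\Omega)\chi$ is admissible. Let $|\lambda|=1$. By Lemma \ref{L:F}, $F_\lambda(y|\nabla\psi|)$ vanishes where $|\nabla\psi|\leq1$, and elsewhere it is at most a dimensional constant times $|\nabla\psi|^d$. So $c(K)$ is at most a dimensional constant times $(\diam\Omega)^d{\rm cap}_d(K,\Omega)$. We conclude with \eqref{e:main} and the inequality $n_V(r)-n_V(0)\leq N_V(er)$.
\hfill$\square$

\medskip
\noindent{\bf End of the proof of Theorem \ref{T:2}.}
We first take $r$ in the sequence $r_n$. A quantity depending on $\epsilon,g,r$ is called {\it negligible} if its modulus tends to $0$ when we take successively the upper limit in $r$, the essential supremum in $g\in\R$, and the limit as $\epsilon\to0$.

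We start with a lower bound for $M_{V_\epsilon}$. Fix $b>0$. Put $l:=\lfloor rb/\Lambda\rfloor$ and $N:=q\dim\cP_l$, so that $N\sim2q(rb/\Lambda)^{d-1}/(d-1)!$. With $\zeta_j$ the eigenvalues of $T_{V_\epsilon}$, define
$$U(\lambda):=\frac{\Lambda^{d-1}}{r^d}\sum_{j\leq N}\log|\zeta_j(r\lambda)|,\qquad
\mathcal L_b(\lambda):=\frac{4q}{d!}\big(b^d+db^{d-1}(y-b)\big).$$
The function $U$ is subharmonic. The function $\mathcal L_b$ is harmonic and is tangent to $qH_\infty$ along the line $y=b$.

For $r$ large we have $\sigma_j(T_{V_\epsilon}(r\lambda))\leq C\big(1+\sigma_j(Q_{K_\epsilon}(r\lambda))\big)$. By Weyl's inequality,
$$\sum_{j\leq N}\log|\zeta_j(r\lambda)|\leq\max_{N'\leq N}\sum_{j\leq N'}\log\sigma_j(Q_{K_\epsilon}(r\lambda))+O(N).$$
Let $y>b$. Apply Proposition \ref{P:main} to the function of Lemma \ref{L:dilute} with $\tau=b$. Here $yD-2m=2(y-b)+2Ay\epsilon$ is positive, so the bound is largest for $N'=N$. We obtain
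$$\limsup_{r\to\infty}U(\lambda)\leq\mathcal L_b(\lambda)+o(1)\quad\text{as }\epsilon\to0,$$
uniformly on bounded subsets of $\{y>b\}$. For fixed $\epsilon$, the functions $U$ are locally uniformly bounded above, by \eqref{e:rough}. By Hartogs' lemma, the maximum of $(U-\mathcal L_b)_+$ on any compact subset of $\{y>b\}$ is negligible.

On the other hand, Lemma \ref{L:low1} with $t=2rb$ gives
$$\liminf_{r\to\infty}U(2ib)\geq\frac{4q}{(d-2)!}\int_0^b\tau^{d-2}(2b-\tau)\,d\tau-o(1)=\mathcal L_b(2ib)-o(1)\quad\text{as }\epsilon\to0 .$$
Map the half-plane $\{y>b\}$ conformally onto a disc, sending $2ib$ to the center. The submean inequality for $U-\mathcal L_b$ on concentric discs shows that its $L^1$ norm on any compact subset of $\{y>b\}$ is negligible.

For $R>1$, consider the half-annulus $\mathcal A:=\{\lambda\in\C_+:\ 1/R<|\lambda|<2R\}$. We have $\Lambda^{d-1}r^{-d}M_{V_\epsilon}(r\lambda)\geq\max(U(\lambda),0)$ for every $b$. Using finitely many closely spaced values of $b$, we deduce that
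\begin{equation}\label{e:Mlow}
\int_{\mathcal A}\Big(qH_\infty(\lambda)-\Lambda^{d-1}r^{-d}M_{V_\epsilon}(r\lambda)\Big)_+\,d{\rm Leb}(\lambda)\quad\text{is negligible.}
\end{equation}

Now let $V=gV_\epsilon$ and $u(\lambda):=\Lambda^{d-1}r^{-d}\log|s_V(r\lambda)|$. By \eqref{e:upper}, Proposition \ref{P:main}, Lemma \ref{L:dilute} and Fatou's lemma, $\int_{\mathcal A}(u-qH_\infty)_+$ is negligible. By Proposition \ref{P:coupling} and \eqref{e:Mlow}, $\int_{\mathcal A}(u-qH_\infty)$ is bounded below by a negligible quantity. Therefore,
\begin{equation}\label{e:L1}
\|u-qH_\infty\|_{L^1(\mathcal A)}\quad\text{is negligible.}
\end{equation}

Let $\mu$ be $\Lambda^{d-1}r^{-d}$ times the sum of the Dirac masses at the points $z/r$, with $z\in\fR_V\setminus\{0\}$. We apply the Laplacian in \eqref{e:L1}, with $R$ arbitrary. It follows that $\int f\,d(\mu-q\mu_\infty)$ is negligible for every smooth $f$ with compact support in the open lower half-plane. As the measures are positive, this remains true for continuous $f$.

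It remains to show that no mass accumulates on $\R$. Put $\Theta(z):=\int_R^{2R}\log^+(t/|z|)\,t\,dt$. By \eqref{e:Jensen},
$$\int\Theta\,d\mu=\frac{\Lambda^{d-1}}{r^d}\int_R^{2R}N_V(rt)\,t\,dt=\frac1{2\pi}\int_{\mathcal A\cap\{|\lambda|>R\}}u\,d{\rm Leb}+O(1/r).$$
By Jensen's formula, $\int\Theta\,d\mu_\infty$ is given by the last integral with $H_\infty$ in place of $u$. So $\int\Theta\,d(\mu-q\mu_\infty)$ is negligible.

Let $0\leq\chi\leq1$ be continuous with compact support in the open lower half-plane. By the previous two paragraphs, $\int(1-\chi)\Theta\,d\mu$ differs from $q\int(1-\chi)\Theta\,d\mu_\infty$ by a negligible quantity. The latter integral is as small as we wish for a suitable $\chi$. Choose $R$ with $\supp\varphi\subset\D(R)$. Then $|\varphi|\lesssim\Theta$, and the decomposition $\varphi=\chi\varphi+(1-\chi)\varphi$ shows that $\int\varphi\,d(\mu-q\mu_\infty)$ is negligible.

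This proves the first assertion along the sequence $r_n$. It extends to all $r$ because $r_{n+1}/r_n\to1$, $\varphi$ is uniformly continuous and $n_V(r)=O(r^d)$.

Finally, apply the first assertion to continuous functions which vanish near $0$ and increase to $\log^+(1/|z|)$. Given $\delta'>0$, we obtain for $\epsilon$ small and almost every $g$
$$\liminf_{r\to\infty}\frac{\Lambda^{d-1}\,dN_V(r)}{r^d}\geq(1-\delta')\frac{dq}{2\pi}\int_0^\pi H_\infty(e^{i\theta})\,d\theta .$$
The second assertion now follows from the last part of Lemma \ref{L:dilute}.
\hfill$\square$

\medskip
\noindent{\bf End of the proof of Theorem \ref{T:3}.}
In this proof, $c$ and $C$ depend only on $d$. After an isometry and a dilation, John's theorem allows us to assume that $a_1=1$ and
$$\prod_k[-a_k/d,a_k/d]\subset K\subset\prod_k[-da_k,da_k].$$
Then $\gamma(K)=(L_1\cdots L_{d-1})^{-1}$. Let $|z|=r$ be large. By Lemma \ref{L:box}, the singular values of $Q_K(z)$ are at most $e^{Cr}$, and at most $C\gamma(K)r^{d-1}$ of them exceed $1$. So $S_K(z)\leq C\gamma(K)r^d$. By \eqref{e:upper} and \eqref{e:Jensen}, we get $N_V(r)\leq C\gamma(K)r^d$ for $r$ large. This gives the upper bound.

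By Lemma \ref{L:low2}, $M_{\ind_K}(ir/2)\geq c\gamma(K)r^d$ for $r$ large. The function $M_{\ind_K}$ is non-negative and subharmonic, and it vanishes on the lower half of the circle $\{|z|=r\}$. The Poisson inequality on $\D(r)$ therefore gives
$$\int_0^\pi M_{\ind_K}(re^{i\theta})\,d\theta\geq c\gamma(K)r^d .$$
We apply Proposition \ref{P:coupling} to the arc length on the upper unit half-circle and use \eqref{e:Jensen}. For almost every $g$, the potential $V=g\ind_K$ satisfies $N_V(r)\geq c\gamma(K)r^d$ for $r=r_n$ large, and hence for all large $r$ by monotonicity. Since
$$N_V(r)\leq N_V(\tau r)+n_V(r)\log(1/\tau)\qquad\text{for }0<\tau<1,$$
the lower bound for $n_V$ follows from the upper bound for $N_V$, on taking $\tau$ small in terms of $d$.
\hfill$\square$

\end{document}
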